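\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\partial\mathbb D}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{\bf\Large Inner Functions, Aleksandrov-Clark Measures, Equilibrium States and Phase Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the thermodynamic formalism of Sinai, Ruelle and Bowen holds for every inner function $F$ with $F(0)=0$, other than a rotation, and every H\"older continuous potential: the transfer operator has a spectral gap, the pressure is real-analytic, and the equilibrium state is unique and Bernoulli. Nothing is assumed about the singular values, the angular derivative or the entropy of $F$. Previously, a spectral gap was known for small potentials and for inner functions with Markov partitions. The main tool is a Schwarz lemma for transfer operators, which takes the place of bounded distortion.

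We also prove an entropy formula for all invariant measures of all inner functions. It identifies our variational problem with the classical one whenever the Lyapunov exponent is finite.

Finally, we allow the Denjoy-Wolff point to lie on the unit circle and determine exactly which H\"older potentials on the Julia set have a spectral gap. The only obstruction is that the point mass at the Denjoy-Wolff point may be an equilibrium state.
\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic map $F:\D\to\D$ is called an {\em inner function} if its radial limits are unimodular at almost every point of the unit circle. The simplest examples are the {\em finite Blaschke products}. We exclude M\"obius transformations throughout, so that the iterates $F^{\circ n}$ converge on the disk to a point $p\in\overline{\D}$, the {\em Denjoy-Wolff point}. If $p=0$, then $F$ is called {\em centered}, and it preserves the normalized Lebesgue measure $m$ on the circle.

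A centered finite Blaschke product is an expanding circle map, to which classical thermodynamic formalism applies. That theory rests on inverse branches and bounded distortion. A general inner function offers neither. On the circle, it may be discontinuous at every point, it may have no angular derivative anywhere, and its fibres may be uncountable.

What every inner function does have is a family of {\em Aleksandrov-Clark measures} $\mu_\alpha$, $\alpha\in\T$, defined by
$$
\int_{\T}\frac{1-|z|^2}{|x-z|^2}\,d\mu_\alpha(x)=\frac{1-|F(z)|^2}{|\alpha-F(z)|^2},\qquad z\in\D.
$$
To a potential $\varphi$, one associates the {\em transfer operator} and the {\em pressure}
$$
\LL_\varphi g(\alpha)=\int_{\T}e^{\varphi}g\,d\mu_\alpha,\qquad
P(\varphi)=\lim_{n\to\infty}\frac1n\log\|\LL_\varphi^n\one\|_\infty .
$$
For a finite Blaschke product, $\LL_\varphi$ is the Ruelle operator of $-\log|F'|+\varphi$.

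Ivrii and Urba\'nski \cite{IU} proved that if $F$ is centered and $\varphi$ has sufficiently small H\"older norm, then $\LL_\varphi$ has a {\em spectral gap}: a simple eigenvalue of maximal modulus, with the remaining spectrum in a smaller disk. They constructed the associated invariant measure, and left open whether it solves a variational problem, and whether it does so uniquely. In this paper, we remove the restrictions on both $F$ and $\varphi$ and answer these questions.

\subsection{Spectral Gap for Centered Inner Functions}

Let $d$ be the arclength distance on the circle, $[g]_\beta$ be the $\beta$-H\"older constant of $g$ and $\|g\|_\beta=\|g\|_\infty+[g]_\beta$. Unless stated otherwise, $0<\beta<1$ and potentials are real-valued.

\begin{theorem}\label{rpf}
Let $F$ be a centered inner function and $\varphi\in C^\beta(\T)$. Set $\lambda=e^{P(\varphi)}$. There are a positive function $\rho_\varphi\in C^\beta(\T)$ and a probability measure $m_\varphi$ with $\int\rho_\varphi\,dm_\varphi=1$ such that
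\begin{equation}\label{eq:rpf}
\Bigl\|\lambda^{-n}\LL_\varphi^ng-\rho_\varphi\int g\,dm_\varphi\Bigr\|_\beta\le C\tau^n\|g\|_\beta,\qquad g\in C^\beta(\T),\quad n\ge0 .
\end{equation}
The constants $C>0$ and $0<\tau<1$ depend only on $\beta$ and on upper bounds for $|F'(0)|<1$ and $[\varphi]_\beta$.
\end{theorem}

In particular, for finite Blaschke products, the constants involve neither the degree nor the distortion. The theorem comes from the following inequality, which we think of as a Schwarz lemma for transfer operators. We write $L=\LL_0$.

\begin{theorem}\label{schwarz}
Let $F$ be a centered inner function and $\theta=(5+|F'(0)|)/6$. For every $0<\beta\le1$ and every real-valued $\beta$-H\"older function $u$,
$$
[\,\log Le^{u}\,]_\beta\le\theta^\beta\,[u]_\beta .
$$
\end{theorem}

This is the estimate one would get if $F$ had inverse branches which contract by the factor $\theta$ and carry constant weights. It holds even though the actual branches may not exist.

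\subsection{Entropy and the Variational Principle}

A Borel probability measure $\nu$ on the circle is {\em invariant} if $F$ has a unimodular radial limit $\nu$-a.e.\ and $F_*\nu=\nu$. We denote its Kolmogorov-Sinai entropy by $h(\nu)$ and its Lyapunov exponent by $\chi(\nu)=\int\log|F'|\,d\nu$. Here $|F'(x)|=\infty$ if $F$ has no finite angular derivative at $x$.

Classically, one maximizes $h(\nu)-\chi(\nu)+\int\varphi\,d\nu$, but for inner functions $h$ and $\chi$ can both be infinite. We therefore compare $\nu$ with its pullback $C_F\nu=\int\mu_\alpha\,d\nu(\alpha)$ and set
$$
I(\nu)=\int_{\T}\log\frac{d\nu}{d(C_F\nu)}\,d\nu .
$$
If $\nu$ is not invariant, or not absolutely continuous with respect to $C_F\nu$, we put $I(\nu)=+\infty$.

\begin{theorem}\label{variational}
Let $F$ be an inner function.

{\em (i)} Every invariant measure satisfies $\chi(\nu)=h(\nu)+I(\nu)$ in $(-\infty,+\infty]$.

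{\em (ii)} For every continuous potential,
$$
P(\varphi)=\max_\nu\Bigl\{\int\varphi\,d\nu-I(\nu)\Bigr\}.
$$

{\em (iii)} If $F$ is centered, then $P$ is real-analytic on $C^\beta(\T)$. For $\varphi\in C^\beta(\T)$, the maximum is attained by $\nu_\varphi=\rho_\varphi m_\varphi$ and by no other measure.
\end{theorem}

We call the maximizers {\em equilibrium states}. By (i), the expression in braces is the classical one whenever $\chi(\nu)<\infty$. Taking $\varphi=0$, we see that for a centered inner function, $h(\nu)\le\chi(\nu)$, and that equality with finite values forces $\nu=m$. Part (i) with $\nu=m$ is Craizer's formula \cite{craizer}.

\subsection{Phase Transitions for General Inner Functions}

When $p\in\T$, the natural phase space is the {\em Julia set} $\J\subset\T$, see Section \ref{sec:julia}. It is the whole circle for centered inner functions, and also for doubly parabolic ones \cite{bargmann}. The operator $\LL_\varphi$ acts on functions on $\J$. For a potential defined on $\J$, we compute the pressure with the supremum over $\J$, and equilibrium states are taken among measures on $\J$.

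\begin{theorem}\label{dichotomy}
Let $F$ be an inner function and $\varphi\in C^\beta(\J)$.

{\em (i)} If $p\notin\J$, then $\LL_\varphi$ has a spectral gap on $C^\beta(\J)$.

{\em (ii)} If $p\in\J$ and
$$
P(\varphi)>\varphi(p)-\log|F'(p)|,
$$
then $\LL_\varphi$ has a spectral gap on $C^\gamma(\J)$ for all small $\gamma>0$. In the parabolic case $|F'(p)|=1$, one can take $\gamma=\beta$.

{\em (iii)} In the remaining case, $\delta_p$ is an equilibrium state, and $\LL_\varphi$ has no spectral gap on $C^\gamma(\J)$ for any $0<\gamma\le\beta$.

In cases {\em (i)} and {\em (ii)}, the pressure is real-analytic near $\varphi$. Moreover, $\varphi$ has exactly one equilibrium state, and its support is $\J$.
\end{theorem}

Whenever $p\in\J$, both (ii) and (iii) occur. As a result, the pressure is real-analytic on all of $C^\beta(\J)$ if and only if $p\notin\J$.

\subsection{Stochastic Laws}

Let $S_ng=\sum_{k=0}^{n-1}g\circ F^{\circ k}$.

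\begin{theorem}\label{stochastic}
Let $F$ be a centered inner function and $\varphi\in C^\beta(\T)$.

{\em (i)} The measure $\nu_\varphi$ has exponential decay of correlations for H\"older observables, and its natural extension is Bernoulli.

{\em (ii)} If $g$ is a real-valued H\"older function with $\int g\,d\nu_\varphi=0$, then $S_ng/\sqrt n$ converges in distribution to a Gaussian $\mathcal N(0,\sigma^2)$. If $F$ is not a finite Blaschke product and $g\not\equiv0$, then $\sigma>0$ and
$$
\sigma\sqrt{2\pi n}\cdot\nu_\varphi\bigl(\{a\le S_ng\le b\}\bigr)\to b-a,\qquad a<b .
$$

{\em (iii)} Under $\nu_\varphi$, the empirical measures $\frac1n\sum_{k<n}\delta_{F^{\circ k}(x)}$ satisfy the large deviation principle with rate function $I(\nu)-\int\varphi\,d\nu+P(\varphi)$.
\end{theorem}

\subsection{Notes and references}

\paragraph*{Inner functions.} The closest earlier work is \cite{IU}. Besides the perturbative theory described above, it constructs Markov partitions for one component inner functions, so that the symbolic theory of \cite{MU} applies to them. It also proves the Central Limit Theorem for small potentials, and the inequality $h\le\chi$, with its equality case, for centered one component inner functions of finite entropy. Aaronson and Nadkarni \cite{AN} studied $L$ and its small perturbations on weighted Hilbert spaces. Craizer \cite{craizer-bernoulli} showed that Lebesgue measure is Bernoulli. For recent limit theorems in the parabolic case, see \cite{aaronson,JP}. To our knowledge, large H\"older potentials have only been treated in the presence of a Markov partition.

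\paragraph*{Methods.} The measures $\mu_\alpha$ are spectral measures of rank one perturbations \cite{clark}. From this point of view, Lemma \ref{derivative} is an instance of the Daletskii-Krein formula \cite{DK}. That $L$ preserves H\"older classes goes back to Matheson \cite{matheson}. The new observation is that the formula controls $\log Lg$ in terms of $\log g$, with a constant less than one.

The passage from Theorem \ref{schwarz} to Theorem \ref{rpf} is the cone argument in \cite{bowen}. Theorem \ref{variational}(ii) is a form of the Donsker-Varadhan formula \cite{DV}, and our proof of Theorem \ref{variational}(i) uses Katok's way of counting orbits \cite{katok}. Theorem \ref{essential} extends Ruelle's bound for smooth expanding maps \cite{ruelle}. The condition in Theorem \ref{dichotomy}(ii) is analogous to the hyperbolicity of a potential for a rational map \cite{DU,IRL}.

\part{Centered Inner Functions}

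\section{Background on Aleksandrov-Clark Measures}

In this section, $F$ is any inner function. A prime on a function on the circle denotes the derivative with respect to arclength.

\subsection{Basic Properties}

Let
$$
k_z(x)=\frac{x+z}{x-z},\qquad K_z=\re k_z,\qquad z\in\D,\quad x\in\T .
$$
Since Poisson integrals are limits of Riemann sums, the span of the Poisson kernels $K_z$ is dense in $C(\T)$ and in $C^1(\T)$. The definition of $\mu_\alpha$ can be written as
\begin{equation}\label{eq:herglotz}
\frac{\alpha+F(z)}{\alpha-F(z)}=Lk_z(\alpha)+ib(\alpha),\qquad b(\alpha)=\im\frac{\alpha+F(0)}{\alpha-F(0)} .
\end{equation}
Let $\mathcal R$ be the Borel set of points where $F$ has a unimodular radial limit, which we denote by $F(x)$. We use the following standard facts, see \cite[Chapter 9]{CMR}.

\begin{itemize}
\item[(A1)] The measures $\mu_\alpha$ are weakly continuous in $\alpha$, and $LK_z=K_{F(z)}$. In particular, $L\one=K_{F(0)}$ lies between two positive constants. Indicating the inner function by a subscript, we have $L_{F\circ G}=L_FL_G$, where M\"obius factors are allowed.
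\item[(A2)] The measure $\mu_\alpha$ is carried by $\{x\in\mathcal R:F(x)=\alpha\}$. Hence $L(g\cdot v\circ F)=v\cdot Lg$ for bounded Borel functions $g,v$.
\item[(A3)] If $F(x)=\alpha$, then $\mu_\alpha(\{x\})=1/|F'(x)|$.
\item[(A4)] By (\ref{eq:herglotz}), $F$ extends analytically across every point outside $\supp\mu_\alpha$. If $\supp\mu_\alpha$ consists of $N<\infty$ points, then $F$ is a Blaschke product of degree $N$. In particular, $\mu_\alpha$ is never a point mass.
\end{itemize}

If $p\in\T$, then by the Julia-Wolff-Carath\'eodory theorem, $F(p)=p$ and $0<|F'(p)|\le1$. Moreover, for each $k\ge0$,
\begin{equation}\label{eq:jwc}
F^{\circ k}(rp)\to p,\qquad\frac{1-|F^{\circ k}(rp)|^2}{1-r^2}\to|F'(p)|^k,\qquad\text{as }r\to1 .
\end{equation}

\subsection{Expansion}

Call a continuous function $\kappa$ a {\em majorant} if $\kappa>1/|F'|$ at every point of the circle. Let $B(x,\delta)$ be the closed arc of radius $\delta$ centered at $x$.

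\begin{lemma}\label{majorant}
The function $1/|F'|$ is bounded and upper semicontinuous. For every majorant $\kappa$, there is a $\delta_0>0$ such that $\mu_\alpha(B(x,\delta_0))\le\kappa(x)$ for all $\alpha,x\in\T$.
\end{lemma}

\begin{proof}
By (A2) and (A3), $1/|F'(x)|=\max_\alpha\mu_\alpha(\{x\})$. If $\alpha_k\to\alpha$, $x_k\to x$ and $\delta_k\to0$, then weak continuity gives
$$
\limsup_{k\to\infty}\mu_{\alpha_k}(B(x_k,\delta_k))\le\mu_\alpha(\{x\})\le1/|F'(x)| .
$$
Both assertions follow by compactness.
\end{proof}

Let $q(x)=|x-p|^{-2}$. We claim that
\begin{equation}\label{eq:q}
Lq\le q\qquad\text{on }\T\setminus\{p\}.
\end{equation}
If $p\in\D$, this follows from $LK_p=K_p$. If $p\in\T$, divide the identity $LK_{rp}=K_{F(rp)}$ by $1-r^2$, and apply (\ref{eq:jwc}) and Fatou's lemma.

\begin{lemma}\label{positive}
If $\nu$ is invariant and $\nu(\{p\})=0$, then $\chi(\nu)>0$.
\end{lemma}

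\begin{proof}
We may assume that $\chi(\nu)<\infty$. Since no $\mu_\alpha$ is a point mass, (\ref{eq:q}) and (A3) give $q(x)/|F'(x)|<q(F(x))$ for $\nu$-a.e.\ $x$. In terms of $u=\log q$, this says that $u-u\circ F<\log|F'|$. The functions $u_N=\min(u,N)$ are bounded, and $u_N-u_N\circ F\le\log^+|F'|$. By invariance and Fatou's lemma,
$$
0=\lim_{N\to\infty}\int(u_N-u_N\circ F)\,d\nu\le\int(u-u\circ F)\,d\nu<\chi(\nu).\qedhere
$$
\end{proof}

\subsection{The Julia Set}\label{sec:julia}

For a finite Blaschke product, $\J$ is the Julia set of the rational map $F$. Otherwise, let $\Sigma_n$ be the set of points on the circle across which $F^{\circ n}$ has no analytic extension. Then $\Sigma_1\ne\emptyset$, and $\J$ is the closure of $\bigcup_n\Sigma_n$, compare \cite{bargmann}.

\begin{lemma}\label{julia}
{\em (i)} The set $\J$ is infinite, and $\supp\mu_\alpha\subset\J$ for every $\alpha\in\J$.

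{\em (ii)} If $g\in C(\J)$ is non-negative and $g\not\equiv0$, then $L^ng>0$ on $\J$ for all large $n$.

{\em (iii)} If $p\in\D$, then $\J=\T$.
\end{lemma}

\begin{proof}
For finite Blaschke products, (i) and (ii) are classical: $\J$ is infinite and completely invariant, and every non-empty relatively open subset of $\J$ is mapped onto $\J$ by all large iterates \cite[Sections 4 and 14]{milnor}. In (i) and (ii), we may thus suppose that $F$ has infinite degree.

(i) Let $\alpha\in\J$ and $x\in\supp\mu_\alpha$. If $x\in\Sigma_1$, there is nothing to prove. Otherwise, $F$ is conformal near $x$ and $F(x)=\alpha$. For $y$ near $x$, $F(y)\in\Sigma_n$ implies $y\in\Sigma_{n+1}$, so $x\in\J$. By (A4), $\supp\mu_\alpha$ is infinite.

(ii) The set $\{g>0\}$ contains a point of some $\Sigma_n$. By (A4), this point lies in the support of every Aleksandrov-Clark measure of $F^{\circ n}$. Hence $L^ng>0$ on $\J$, and positivity persists under further iteration.

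(iii) The norms $\|L^n\one\|_\infty$ are bounded and $L^nK_z\to K_p$ uniformly. By density, $L^ng\to K_p\int g\,dm$ for every continuous $g$. In view of (i), a continuous function that vanishes on $\J$ has zero integral, so $\J=\T$.
\end{proof}

\section{A Schwarz Lemma for Transfer Operators}

\subsection{Differentiating the Aleksandrov-Clark Measures}

For $g\in C^1(\T)$, define the divided difference
$$
Dg(e^{is},e^{it})=\frac{g(e^{is})-g(e^{it})}{2}\,\cot\frac{s-t}2,\qquad Dg(x,x)=g'(x).
$$
It is continuous on the torus, and $|Dg(x,y)|\le|g(x)-g(y)|/d(x,y)$ for $x\neq y$.

\begin{lemma}\label{derivative}
Let $F$ be an inner function and $g\in C^1(\T)$. Then $Lg\in C^1(\T)$ and
\begin{equation}\label{eq:derivative}
(Lg)'(\alpha)=\iint Dg(x,y)\,d\mu_\alpha(x)\,d\mu_\alpha(y)+b(\alpha)\,Lg(\alpha).
\end{equation}
\end{lemma}

\begin{proof}
The right hand side is a bounded operator from $C^1$ to $C$ which commutes with complex conjugation. By density, it suffices to take $g=k_z$. From
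$$
k_z(x)-k_z(y)=\frac{2z(y-x)}{(x-z)(y-z)},\qquad k_z(x)k_z(y)-1=\frac{2z(x+y)}{(x-z)(y-z)},
$$
we get $Dk_z(x,y)=\frac1{2i}\bigl(k_z(x)k_z(y)-1\bigr)$. Setting $M=L\one$, we see that the double integral equals $\frac1{2i}\bigl((Lk_z)^2-M^2\bigr)$.

Let $H_z(\alpha)$ be the left hand side of (\ref{eq:herglotz}), so that $H_z=Lk_z+ib$ and $H_0=M+ib$. Direct differentiation in $\alpha$ gives $H_z'=\frac1{2i}(H_z^2-1)$. Taking the real part at $z=0$ yields $M'=bM$. Therefore,
$$
(Lk_z)'=M'+\frac{H_z^2-H_0^2}{2i}=bM+\frac{(Lk_z)^2-M^2}{2i}+b\,(Lk_z-M),
$$
which is (\ref{eq:derivative}).
\end{proof}

\subsection{Contraction}

\begin{proof}[Proof of Theorem \ref{schwarz}]
Write $Tu=\log Le^u$ and $A=[u]_\beta$.

\medskip

{\em Step 1: $\beta=1$.} After mollifying, we may assume that $u\in C^1$. Since $F$ is centered, $b=0$ and each $\mu_\alpha$ is a probability measure. Comparing the coefficients of $z$ in (\ref{eq:herglotz}) gives $\int\overline y\,d\mu_\alpha(y)=\overline\alpha F'(0)$.

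Let $g=e^u$ and $t=d(x,y)/2\in[0,\pi/2]$. We use the elementary inequalities
$$
|g(x)-g(y)|\le|u(x)-u(y)|\cdot\frac{g(x)+g(y)}2,\qquad
t\cot t\le1-\frac{\sin^2t}3=\frac{5+\re(x\overline y)}6 .
$$
Together, they give
$$
|Dg(x,y)|\le A\cdot\frac{g(x)+g(y)}2\cdot\frac{5+\re(x\overline y)}6 .
$$
By Lemma \ref{derivative} and the symmetry in $x$ and $y$,
$$
|(Lg)'(\alpha)|\le A\int g(x)\,\frac{5+\re(x\overline\alpha F'(0))}6\,d\mu_\alpha(x)\le\theta A\cdot Lg(\alpha).
$$
Thus $|(Tu)'|\le\theta A$.

\medskip

{\em Step 2: $\beta<1$.} By concavity,
\begin{equation}\label{eq:tangent}
t^\beta\le(1-\beta)s^\beta+\beta s^{\beta-1}t,\qquad s>0,\quad t\ge0 .
\end{equation}
The function $v(x)=\min_y\{u(y)+\beta As^{\beta-1}d(x,y)\}$ has Lipschitz constant at most $\beta As^{\beta-1}$, and (\ref{eq:tangent}) shows that $v\le u\le v+(1-\beta)As^\beta$. As $T$ is monotone and commutes with the addition of constants, Step 1 gives
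$$
Tu(x)-Tu(y)\le(1-\beta)As^\beta+\theta\beta As^{\beta-1}d(x,y).
$$
For $s=\theta\,d(x,y)$, the right hand side is $A\theta^\beta d(x,y)^\beta$.
\end{proof}

By conformal invariance, the theorem gives a distortion estimate for all inner functions.

\begin{corollary}\label{distortion}
Let $F$ be any inner function and $u_0,\dots,u_{n-1}$ be real-valued $A$-Lipschitz functions on $\T$. Then $\Phi=\LL_{u_{n-1}}\cdots\LL_{u_0}\one$ is Lipschitz, and
$$
|(\log\Phi)'(\alpha)|\le\frac{4(An+2)}{|\alpha-p|^2}\qquad\text{for a.e. }\alpha\in\T .
$$
\end{corollary}

\begin{proof}
For $z\in\D$, put $|u|_z=\|u'/K_z\|_\infty$. Let $M_z$ be an automorphism of the disk with $M_z(0)=z$. Then $|u|_z=[u\circ M_z]_1$ and $L_{M_z}(g\circ M_z)=K_zg$. Applying Theorem \ref{schwarz} to the centered inner function $M_{F(z)}^{-1}\circ F\circ M_z$, we obtain
\begin{equation}\label{eq:invariant}
\biggl|\log\frac{L(K_ze^u)}{K_{F(z)}}\biggr|_{F(z)}\le|u|_z .
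\end{equation}
Let $z_k=F^{\circ k}(z)$. We have $|u_k|_{z_k}\le4A/(1-|z_k|^2)$. Also,
$$
|(\log K_z)'(x)|\le\frac2{|x-z|}\le\frac4{|x-z|^2},
$$
so that $|\log K_z|_z\le4/(1-|z|^2)$. Starting from $\one=K_ze^{-\log K_z}$ and applying (\ref{eq:invariant}) $n$ times, we get
$$
|(\log\Phi)'(\alpha)|\le\frac4{|\alpha-z_n|^2}\biggl(1+\frac{1-|z_n|^2}{1-|z|^2}+A\sum_{k=0}^{n-1}\frac{1-|z_n|^2}{1-|z_k|^2}\biggr).
$$
If $p\in\D$, take $z=p$. If $p\in\T$, let $z\to p$ radially. By (\ref{eq:jwc}), each ratio in the parentheses has a limit which is at most $1$.
\end{proof}

\subsection{The Ruelle-Perron-Frobenius Theorem}

\begin{proof}[Proof of Theorem \ref{rpf}]
Let $a=\theta^\beta$ and $A=a[\varphi]_\beta/(1-a)$. Here we are free to replace $\theta<1$ and $[\varphi]_\beta$ by upper bounds. Let $\Lambda_B$ be the cone of positive functions $g$ with $[\log g]_\beta\le B$. By Theorem \ref{schwarz},
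$$
\LL_\varphi\Lambda_{A+s}\subset\Lambda_{A+as},\qquad s\ge0 .
$$

{\em Step 1.} The map $u\mapsto\log\LL_\varphi e^u-\log(\LL_\varphi e^u)(1)$ preserves the compact convex set $\{u:[u]_\beta\le A,\ u(1)=0\}\subset C(\T)$. By Schauder's theorem, $\LL_\varphi$ has an eigenfunction $\rho_\varphi\in\Lambda_A$. Since $\rho_\varphi$ is positive, the eigenvalue is $\lambda=e^{P(\varphi)}$. Similarly, $\LL_\varphi^*$ has a probability eigenmeasure $m_\varphi$, and pairing it with $\rho_\varphi$ shows that its eigenvalue is also $\lambda$. We normalize so that $\int\rho_\varphi\,dm_\varphi=1$.

\medskip

{\em Step 2.} Let $\Lambda=\{g\in\Lambda_{A+1}:\int g\,dm_\varphi=1\}$. Every $g\in\Lambda$ takes the value $1$, so $\|\log g\|_\beta$ is bounded in terms of $A$. If $g\in\Lambda$, then $f=\lambda^{-1}\LL_\varphi g\in\Lambda\cap\Lambda_{A+a}$, and $\|\rho_\varphi/f\|_\beta$ is bounded in terms of $A$. Hence there is an $\eps=\eps(A,a)\in(0,1)$ such that $1-\eps\rho_\varphi/f\in\Lambda_{1-a}$. Multiplying by $f$, we find that
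$$
f=\eps\rho_\varphi+(1-\eps)g_1,\qquad g_1\in\Lambda .
$$
By induction, $\lambda^{-n}\LL_\varphi^ng-\rho_\varphi=(1-\eps)^n(g_n-\rho_\varphi)$ with $g_n\in\Lambda$. This proves (\ref{eq:rpf}) for $g\in\Lambda_{A+1}$. A real-valued $g$ with $\|g\|_\beta\le1$ is the difference of the functions $g+2$ and $2$, which lie in $\Lambda_1$. The general case follows by linearity.
\end{proof}

As a consequence, $\nu_\varphi$ is the limit of the classical Gibbs states along any approximation of $F$ by centered finite Blaschke products:

\begin{corollary}
Suppose that centered inner functions $F_k$ converge locally uniformly to a centered inner function $F$. For $\varphi\in C^\beta(\T)$, the pressures of $\varphi$ converge, and the measures $\nu_\varphi$ converge weakly, to those of $F$.
\end{corollary}

\begin{proof}
By (A1) and density, $L_{F_k}g\to L_Fg$ uniformly for every continuous $g$. The logarithms of the eigenfunctions are bounded in $C^\beta$. Therefore, every subsequence of the triples $(\lambda,\rho_\varphi,m_\varphi)$ has a limit point. This limit satisfies the eigenvalue equations and the normalization for $F$, which determine it by (\ref{eq:rpf}).
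\end{proof}

\part{General Inner Functions}

\section{The Variational Principle}

From now on, the Denjoy-Wolff point is arbitrary. It will be convenient to allow upper semicontinuous potentials $\varphi:\T\to[-\infty,\infty)$. By submultiplicativity,
$$
P(\varphi)=\inf_n\frac1n\log\|\LL_\varphi^n\one\|_\infty .
$$
We extend a potential on $\J$ by $-\infty$ to the rest of the circle. This does not change its pressure, since $\LL_\varphi^n\one\le C\sup_{\J}\LL_\varphi^{n-1}\one$ on $\T$.

\subsection{Pressure and Relative Entropy}

\begin{lemma}\label{duality}
For every Borel probability measure $\nu$ on the circle,
$$
I(\nu)=\sup_{u\in C(\T)}\int(u-\log Le^u)\,d\nu=\sup_{\varphi\in C(\T)}\Bigl\{\int\varphi\,d\nu-P(\varphi)\Bigr\}.
$$
In particular, $I$ is lower semicontinuous.
\end{lemma}

\begin{proof}
{\em Step 1.} Denote the first supremum by $J$. It does not change if we admit bounded Borel functions, as these can be approximated in $L^1(\nu+C_F\nu)$ by uniformly bounded continuous ones. Recall that
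$$
H:=\sup_{u\text{ bounded Borel}}\Bigl\{\int u\,d\nu-\int e^u\,d(C_F\nu)+1\Bigr\}
$$
equals $\int\log\frac{d\nu}{d(C_F\nu)}\,d\nu$ if $\nu\ll C_F\nu$, and is infinite otherwise. Since $\log t\le t-1$, we have $J\ge H$.

If $J<\infty$, then $\nu\ll C_F\nu$, and so $\nu(\mathcal R)=1$ by (A2). Taking $u=v\circ F$ on $\mathcal R$ gives
$$
\int(v\circ F-v)\,d\nu\le J+\int\log L\one\,d\nu
$$
for all bounded Borel $v$. By scaling $v$, we see that $\nu$ is invariant. Thus $J\ge I(\nu)$.

Conversely, suppose that $\nu$ is invariant. The function $\tilde u=u-(\log Le^u)\circ F$ satisfies $Le^{\tilde u}=\one$. Hence $\int(u-\log Le^u)\,d\nu=\int\tilde u\,d\nu\le H=I(\nu)$.

\medskip

{\em Step 2.} If $\varphi=u-\log Le^u$, then $\LL_\varphi$ fixes the positive function $Le^u$, so $P(\varphi)=0$. Thus the second supremum is at least $J$. For the opposite inequality, let $\varphi$ be continuous and $r>e^{P(\varphi)}$. The positive continuous function
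\begin{equation}\label{eq:w}
w=\sum_{n=0}^\infty r^{-n}\LL_\varphi^n\one\qquad\text{satisfies}\qquad\LL_\varphi w<rw .
\end{equation}
For $u=\varphi+\log w$, we get $u-\log Le^u\ge\varphi-\log r$, so $J\ge\int\varphi\,d\nu-\log r$.
\end{proof}

The next lemma contains Theorem \ref{variational}(ii).

\begin{lemma}\label{usc}
If $\varphi$ is upper semicontinuous, then $P(\varphi)=\max_\nu\{\int\varphi\,d\nu-I(\nu)\}$. If continuous potentials $\varphi_k$ decrease to $\varphi$, then $P(\varphi_k)\to P(\varphi)$.
\end{lemma}

\begin{proof}
On $C(\T)$, the pressure is finite and monotone, it satisfies $P(\varphi+c)=P(\varphi)+c$, and it is convex by H\"older's inequality. By the Hahn-Banach theorem, it has a subgradient $\nu$ at every point $\varphi$, and $\nu$ must be a probability measure. Lemma \ref{duality} then gives $I(\nu)=\int\varphi\,d\nu-P(\varphi)$. It also shows that no other measure gives a larger value.

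For the general case, recall that if upper semicontinuous functions on a compact space decrease to a limit, then their maxima decrease to the maximum of the limit. We apply this to $\LL_{\varphi_k}^n\one$ for each fixed $n$, and to $\nu\mapsto\int\varphi_k\,d\nu-I(\nu)$.
\end{proof}

\begin{lemma}\label{split}
If $\nu(\{p\})=0$, then $I(\nu)\ge0$. If moreover $\nu$ is invariant and $p\in\T$, then
$$
I\bigl(t\delta_p+(1-t)\nu\bigr)=t\log|F'(p)|+(1-t)I(\nu),\qquad0\le t\le1 .
$$
\end{lemma}

\begin{proof}
Let $u=\log\min(q,N)$. By (\ref{eq:q}), $u-\log Le^u$ is non-negative on $\{q\le N\}$, and it is at least $-\log\|L\one\|_\infty$ elsewhere. Letting $N\to\infty$ in Lemma \ref{duality} gives $I(\nu)\ge0$.

The measures $\delta_p$ and $C_F\delta_p=\mu_p$ are carried by $F^{-1}(p)$, while $\nu$ and $C_F\nu$ are carried by its complement. We may therefore compute the Radon-Nikodym derivative on each set separately. At $p$, it equals $|F'(p)|$ by (A3).
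\end{proof}

\subsection{The Entropy Formula}

The substantial half of Theorem \ref{variational}(i) is $h+I\le\chi$. To prove it, one needs to move orbits with different endpoints to a common endpoint. Corollary \ref{distortion} does this without inverse branches.

\begin{proof}[Proof of Theorem \ref{variational}(i)]
{\em Step 1.} We first show that $\chi(\nu)\le h(\nu)+I(\nu)$. We may assume that $I(\nu)<\infty$. Let $j=d\nu/d(C_F\nu)$. By (A2),
$$
\int g\cdot v\circ F\,d\nu=\int v\cdot L(jg)\,d\nu
$$
for bounded Borel $g,v$. Hence the conditional measures of $\nu$ on the fibres of $F$ are $\nu_\alpha=j\mu_\alpha$, and $\nu_{F(x)}(\{x\})=j(x)/|F'(x)|$ for $\nu$-a.e.\ $x$. If $\xi$ is a finite partition and $\mathcal B$ is the Borel $\sigma$-algebra, then
$$
-\int\log\nu_{F(x)}(\xi(x))\,d\nu(x)=H_\nu(\xi\,|\,F^{-1}\mathcal B)\le h(\nu,\xi)\le h(\nu).
$$
As $\xi$ increases to the partition into points, the left hand side increases to $\chi(\nu)-I(\nu)$.

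\medskip

{\em Step 2.} For the reverse inequality, we may assume that $\chi(\nu)<\infty$. By Lemma \ref{duality} and density, it suffices to show that
\begin{equation}\label{eq:goal}
h(\nu)-\chi(\nu)+\int\varphi\,d\nu\le P(\varphi)
\end{equation}
for every Lipschitz potential $\varphi$ on $\T$. Each term on the left is the average of its values on the ergodic components, so we may assume that $\nu$ is ergodic. For $\nu=\delta_p$, (\ref{eq:goal}) follows from $\LL_\varphi^n\one(p)\ge(e^{\varphi(p)}/|F'(p)|)^n$. We may thus assume that $\nu(\{p\})=0$. Let $Y\subset\T\setminus\{p\}$ be a closed arc with $\nu(Y)>3/4$.

Fix a finite partition $\xi$ into arcs whose endpoints have measure zero, and let $h=h(\nu,\xi)$. The supremum of $h$ over such partitions is $h(\nu)$. Given a small $\eps>0$, choose $\eta>0$ so that the $\eta$-neighbourhood $U$ of the endpoints has measure less than $\eps$.

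Let $\xi^n=\bigvee_{k<n}F^{-k}\xi$, and let $G_n$ be the set of points $x$ such that $F^{\circ n}(x)\in Y$ and
$$
\nu(\xi^n(x))\le e^{-n(h-\eps)},\qquad S_n\one_U(x)\le\eps n,
$$
$$
S_n(\varphi-\log|F'|)(x)\ge n\Bigl(\int\varphi\,d\nu-\chi(\nu)-\eps\Bigr).
$$
By the theorems of Birkhoff and Shannon-McMillan-Breiman, $\nu(G_n)\ge1/2$ for large $n$.

\medskip

{\em Step 3.} Write $x_k=F^{\circ k}(x)$. Let $E\subset G_n$ be a maximal set such that
$$
\sum_{k<n}d(x_k,x_k')\ge\eps\eta n\qquad\text{for all distinct }x,x'\in E .
$$
Distinct points of $E$ have distinct itineraries with respect to a partition into arcs shorter than $\eps\eta$. Therefore, $\#E\le e^{Bn}$ with $B=B(\eps,\eta)$.

By maximality, for every $y\in G_n$, there is an $x\in E$ with $\sum_{k<n}d(x_k,y_k)<\eps\eta n$. The $\xi$-itineraries of $x$ and $y$ can only differ at times when $x_k\in U$ or $d(x_k,y_k)\ge\eta$, and there are at most $2\eps n$ such times. At most $e^{c(\eps)n}$ itineraries are this close to a given one, where $c(\eps)\to0$ as $\eps\to0$. Covering $G_n$ by elements of $\xi^n$, we get
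\begin{equation}\label{eq:many}
\#E\ge\tfrac12\,e^{n(h-\eps-c(\eps))}.
\end{equation}

{\em Step 4.} Let $A=2B/(\eps\eta)$. For $x\in E$, set $u_k=\varphi-A\,d(\cdot,x_k)$ and $\Phi_x=\LL_{u_{n-1}}\cdots\LL_{u_0}\one$. Explicitly,
$$
\Phi_x(\alpha)=\int\cdots\int\exp\Bigl(\sum_{k<n}\bigl\{\varphi(y_k)-A\,d(y_k,x_k)\bigr\}\Bigr)\,d\mu_{y_1}(y_0)\cdots d\mu_\alpha(y_{n-1}).
$$
For any sequence $(y_k)$, at most one $x\in E$ satisfies $\sum_kd(y_k,x_k)<\eps\eta n/2$. Hence $\sum_{x\in E}e^{-A\sum_kd(y_k,x_k)}\le2$, and
$$
\sum_{x\in E}\Phi_x\le2\,\LL_\varphi^n\one .
$$
On the other hand, keeping only the atom $(y_k)=(x_k)$ gives
$$
\Phi_x(x_n)\ge\exp S_n(\varphi-\log|F'|)(x).
$$
By Corollary \ref{distortion}, $|(\log\Phi_x)'|\le Cn$ on the arc $Y$, where $C$ does not depend on $x$ or $n$. As $x_n\in Y$, it follows that $\int_Y\Phi_x\,dm\ge(c_1/n)\,\Phi_x(x_n)$, with $c_1>0$ independent of $x$ and $n$. Summing over $E$,
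$$
\frac{c_1}n\cdot\#E\cdot\exp\Bigl\{n\Bigl(\int\varphi\,d\nu-\chi(\nu)-\eps\Bigr)\Bigr\}\le2\,\|\LL_\varphi^n\one\|_\infty .
$$
We insert (\ref{eq:many}), let $n\to\infty$, then let $\eps\to0$, and finally take the supremum over $\xi$. This proves (\ref{eq:goal}).
\end{proof}

\begin{remark}
For $t>1$, the potential $(1-t)\log|F'|$ is upper semicontinuous, and its transfer operator is $g\mapsto\sum_{F(x)=\alpha}|F'(x)|^{-t}g(x)$. By Lemma \ref{usc} and the entropy formula, its pressure is the maximum of $h(\nu)-t\chi(\nu)$ over invariant measures with $\chi(\nu)<\infty$, or $-\infty$ if there are none. We make no claim about uniqueness for these potentials.
\end{remark}

\section{Spectral Gap and Phase Transitions}

Without an interior fixed point, there need not be a uniform contraction. We recover it locally from Lemma \ref{derivative}: when $g$ oscillates rapidly, only pairs $(x,y)$ near the diagonal matter, and their mass is controlled by $1/|F'|$.

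\subsection{A Weighted Two-Norm Inequality}

Fix a majorant $\kappa$, and let $\delta_0$ be as in Lemma \ref{majorant}.

\begin{lemma}\label{local}
Let $0<\delta\le\delta_0$ and let $a\ge0$ be continuous. Suppose that $|v(x)-v(y)|\le a(x)\,d(x,y)$ whenever $d(x,y)\le\delta$. Then $Lv$ is Lipschitz, and
$$
|(Lv)'|\le L(\kappa a)+C(F,\delta)\,\|v\|_\infty\qquad\text{a.e.}
$$
\end{lemma}

\begin{proof}
The hypothesis is preserved when $v$ and $a$ are convolved with the same non-negative bump function, so we may assume that $v\in C^1$. Then $|Dv(x,y)|\le a(x)$ if $d(x,y)\le\delta$, and $|Dv(x,y)|\le2\|v\|_\infty/\delta$ otherwise. Integrate first in $y$ in (\ref{eq:derivative}) and use $\mu_\alpha(B(x,\delta))\le\kappa(x)$.
\end{proof}

For a positive continuous weight $w$, consider the seminorm
$$
[g]_{\beta,w}=\sup_{x\ne y}\frac{|g(x)-g(y)|}{w(y)\,d(x,y)^\beta},
$$
which is equivalent to $[g]_\beta$.

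\begin{lemma}\label{weighted}
Let $w,W$ be positive continuous functions with $L(\kappa^\beta w)<W$ on $\T$. There is a constant $C$ such that
$$
[Lg]_{\beta,W}\le[g]_{\beta,w}+C\|g\|_\infty,\qquad g\in C^\beta(\T).
$$
\end{lemma}

\begin{proof}
Put $a=\kappa^{\beta-1}w$ and $c=\kappa^\beta w$. Choose $\eta>0$, and then $0<\delta\le\delta_0$, so that whenever $d(x,y)\le2\delta$,
$$
a(y)\le(1+\eta)a(x),\qquad c(y)\le(1+\eta)c(x),\qquad(1+\eta)Lc(y)\le W(x).
$$
By homogeneity, it suffices to show that if $[g]_{\beta,w}\le1$ and $\eps=d(\alpha,\alpha')>0$, then
\begin{equation}\label{eq:weighted}
|Lg(\alpha')-Lg(\alpha)|\le W(\alpha)\eps^\beta+C\eps\|g\|_\infty .
\end{equation}
After multiplying $g$ by a unimodular constant and taking the real part, we may assume that $g$ is real-valued. The estimate is trivial when $\eps$ is bounded below, so we may also assume that $\eps\le\delta$ and $\beta^{-1/(1-\beta)}\|\kappa\|_\infty\,\eps\le\delta$.

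We regularize $g$ at the variable scale $\eps\kappa$ by setting
$$
v(x)=\min_y\bigl\{g(y)+\beta\eps^{\beta-1}a(y)\,d(x,y)\bigr\}.
$$
Then $\min g\le v\le g$, so $\|v\|_\infty\le\|g\|_\infty$. Let $y=y(x)$ be a minimizer, $t=d(x,y)$ and $s=\eps\kappa(y)$. We have
$$
0\le g(x)-v(x)\le w(y)\,(t^\beta-\beta s^{\beta-1}t).
$$
This forces $t\le\beta^{-1/(1-\beta)}s\le\delta$. By (\ref{eq:tangent}), it also gives
$$
0\le g(x)-v(x)\le(1-\beta)\eps^\beta c(y)\le(1+\eta)(1-\beta)\eps^\beta c(x).
$$
Hence $0\le Lg-Lv\le(1-\beta)\eps^\beta W(\alpha)$ at both $\alpha$ and $\alpha'$.

If $d(x,x')\le\delta$, then $y(x)$ and $y(x')$ lie within $2\delta$ of $x$. Using each as a competitor for the other point, we get
$$
|v(x)-v(x')|\le(1+\eta)\beta\eps^{\beta-1}a(x)\,d(x,x').
$$
As $\kappa a=c$, integrating the bound of Lemma \ref{local} from $\alpha$ to $\alpha'$ gives
$$
|Lv(\alpha')-Lv(\alpha)|\le\beta\eps^\beta W(\alpha)+C\eps\|g\|_\infty .
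$$
Adding the two estimates proves (\ref{eq:weighted}).
\end{proof}

\subsection{The Essential Spectral Radius}

We use Hennion's theorem \cite{hennion} in the following form: if a bounded operator $\LL$ on $C^\beta(\J)$ satisfies $\|\LL^ng\|_\beta\le Cr^n\|g\|_\beta+C_n\|g\|_\infty$ for all $n$, then its essential spectral radius $r_e(\LL)$ is at most $r$.

\begin{theorem}\label{essential}
For every complex-valued $\psi\in C^\beta(\J)$, the operator $\LL_\psi$ is bounded on $C^\beta(\J)$, and
$$
r_e(\LL_\psi)\le\exp P\bigl(\re\psi-\beta\log|F'|\bigr).
$$
\end{theorem}

\begin{proof}
Let $r$ exceed the right hand side. Extend $\psi$ to a function in $C^\beta(\T)$, and let $\psi_k=\psi-k\dist(\cdot,\J)$. Choose majorants $\kappa_k$ which decrease to $1/|F'|$. The continuous potentials $\re\psi_k+\beta\log\kappa_k$ decrease to the potential which equals $\re\psi-\beta\log|F'|$ on $\J$ and $-\infty$ elsewhere. By Lemma \ref{usc}, we can fix $k$ so that $P(\re\psi_k+\beta\log\kappa_k)<\log r$.

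By (\ref{eq:w}), there is a positive continuous $w$ with $L(\kappa_k^\beta e^{\re\psi_k}w)<rw$. Clearly,
$$
[e^{\psi_k}g]_{\beta,\,e^{\re\psi_k}w}\le[g]_{\beta,w}+C\|g\|_\infty .
$$
Lemma \ref{weighted} now gives $[\LL_{\psi_k}g]_{\beta,w}\le r[g]_{\beta,w}+C\|g\|_\infty$. Iterating,
$$
\|\LL_{\psi_k}^ng\|_\beta\le Cr^n\|g\|_\beta+C_n\|g\|_\infty,\qquad g\in C^\beta(\T).
$$
Any function in $C^\beta(\J)$ has an extension to the circle whose H\"older constant and supremum norm are at most twice as large. By Lemma \ref{julia}(i), the restriction of $\LL_{\psi_k}^ng$ to $\J$ is $\LL_\psi^n(g|_{\J})$. The inequality therefore passes to $\J$, and Hennion's theorem applies.
\end{proof}

\begin{lemma}\label{drop}
Let $\varphi\in C(\J)$. Suppose that either $p\notin\J$, or $p\in\J$ and
\begin{equation}\label{eq:hyperbolic}
P(\varphi)>\varphi(p)-(1+\beta)\log|F'(p)| .
\end{equation}
Then $P(\varphi-\beta\log|F'|)<P(\varphi)$.
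\end{lemma}

\begin{proof}
Since $P(\varphi)$ is finite, we may assume that the left hand side is finite. By Lemma \ref{usc}, it is the value of $\int\varphi\,d\nu-I(\nu)-\beta\chi(\nu)$ at some invariant measure $\nu$ on $\J$.

If $\nu(\{p\})=0$, this value is less than $P(\varphi)$ by Lemma \ref{positive}. If $\nu=\delta_p$, it is less than $P(\varphi)$ by (\ref{eq:hyperbolic}). In general, $\nu$ is a convex combination of invariant measures of these two kinds, and by Lemma \ref{split}, the value is the corresponding convex combination.
\end{proof}

\subsection{The Leading Eigenvalue}

\begin{lemma}\label{leading}
Let $\varphi\in C^\beta(\J)$, and suppose that $r_e(\LL_\varphi)$ is less than the spectral radius of $\LL_\varphi$ on $C^\beta(\J)$. Then $\LL_\varphi$ has a spectral gap, with leading eigenvalue $\lambda=e^{P(\varphi)}$, a positive eigenfunction $\rho_\varphi$, and a probability eigenmeasure $m_\varphi$ with support $\J$. The pressure is real-analytic near $\varphi$. When normalized to have mass one, $\nu_\varphi=\rho_\varphi m_\varphi$ is the only equilibrium state of $\varphi$.
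\end{lemma}

\begin{proof}
{\em Step 1.} The spectral radius is at least $\lambda$, since $\|\cdot\|_\beta\ge\|\cdot\|_\infty$. By assumption, it is the modulus of an eigenvalue, and so it is at most $\lambda$. Let $g$ be a corresponding eigenfunction with $\|g\|_\infty=1$. Then $\LL_\varphi|g|\ge\lambda|g|$, whence
$$
(t-\LL_\varphi)^{-1}\one\ge\frac{|g|}{t-\lambda},\qquad t>\lambda .
$$
The left hand side is meromorphic in $t$ near $\lambda$, so it has a pole there. Its leading Laurent coefficient $\rho_\varphi$ is a non-negative eigenfunction with eigenvalue $\lambda$. By Lemma \ref{julia}(ii), $\rho_\varphi>0$. Consider the Markov operator
\begin{equation}\label{eq:Q}
Qg=\frac{\LL_\varphi(\rho_\varphi g)}{\lambda\rho_\varphi}.
\end{equation}
Its transition probabilities are equivalent to the measures $\mu_\alpha$, so Lemma \ref{julia}(ii) holds for $Q$ as well.

\medskip

{\em Step 2.} Suppose that $Q(e^{i\zeta}g)=\omega g$, where $\zeta$ and $g\not\equiv0$ are continuous, $\zeta$ is real-valued and $|\omega|=1$. The function $f=\|g\|_\infty-|g|\ge0$ vanishes somewhere and satisfies $Q^nf\le f$. By Lemma \ref{julia}(ii), $f\equiv0$. Equality in the triangle inequality then shows that
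\begin{equation}\label{eq:rigid}
e^{i\zeta(x)}g(x)=\omega\,g(\alpha),\qquad\alpha\in\J,\quad x\in\supp\mu_\alpha .
\end{equation}
Now take $\zeta=0$ and fix $\alpha,x\in\J$. By (\ref{eq:rigid}), $g=\omega^ng(\alpha)$ almost everywhere for the $n$-step transition probability from $\alpha$. For large $n$, this measure charges any given neighbourhood of $x$. Thus $\omega^ng(\alpha)\to g(x)$, which implies that $\omega=1$ and that $g$ is constant.

As $Q$ does not increase the supremum norm, it has no Jordan block at $1$. This proves the spectral gap. The functional $g\mapsto\lim Q^ng$ is given by a probability measure $\nu_\varphi$, which has full support by Lemma \ref{julia}(ii). We set $m_\varphi=\nu_\varphi/\rho_\varphi$ and scale $\rho_\varphi$ so that $m_\varphi$ has mass one.

\medskip

{\em Step 3.} Since $C^\beta(\J)$ is an algebra, $\LL_{\varphi+\psi}$ depends holomorphically on $\psi\in C^\beta(\J)$. By analytic perturbation theory \cite{kato}, the gap persists for small $\psi$ and the leading eigenvalue is holomorphic. For real $\psi$, it equals $e^{P(\varphi+\psi)}$ by Step 1. Differentiating the eigenvalue equation and integrating against $m_\varphi$ gives
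$$
\frac d{dt}\Big|_{t=0}P(\varphi+t\psi)=\int\psi\,d\nu_\varphi .
$$
An equilibrium state $\nu$ exists by Lemma \ref{usc}, and it satisfies $P(\varphi+t\psi)\ge P(\varphi)+t\int\psi\,d\nu$ for all real $t$. Hence $\int\psi\,d\nu=\int\psi\,d\nu_\varphi$ for every H\"older $\psi$, and $\nu=\nu_\varphi$.
\end{proof}

Together with Theorem \ref{rpf}, the lemma proves Theorem \ref{variational}(iii).

\begin{proof}[Proof of Theorem \ref{dichotomy}]
In case (i), Theorem \ref{essential} and Lemma \ref{drop} give $r_e(\LL_\varphi)<e^{P(\varphi)}$, so Lemma \ref{leading} applies. In case (ii), we argue in the same way on $C^\gamma(\J)$. Indeed, (\ref{eq:hyperbolic}) holds with $\gamma$ in place of $\beta$ for all small $\gamma$, and for all $\gamma$ if $|F'(p)|=1$.

In the remaining case, $p\in\J$ and $P(\varphi)\le\varphi(p)-I(\delta_p)$, so $\delta_p$ is an equilibrium state. Its support is not $\J$, which rules out a spectral gap by Lemma \ref{leading}.
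\end{proof}

\begin{remark}
Suppose that $p\in\J$ and let $\psi=d(\cdot,p)$. Since $\log|F'(p)|\le0$, Lemmas \ref{usc} and \ref{split} show that $P(t\psi)=-\log|F'(p)|$ for all $t\le0$. On the other hand, by Lemma \ref{julia}(ii), there are $N$ and $c>0$ such that $\LL_{t\psi}^N\one\ge tL^N\psi\ge ct$ on $\J$ for all $t>0$. Hence $P(t\psi)\to\infty$ as $t\to\infty$. Both (ii) and (iii) therefore occur along this line, and $t\mapsto P(t\psi)$ is not real-analytic.
\end{remark}

\section{Stochastic Laws for Equilibrium States}

We now prove Theorem \ref{stochastic}. Let $Q$ be given by (\ref{eq:Q}), and let $(X_n)_{n\in\mathbb Z}$ be the stationary Markov chain with transition operator $Q$ and marginal $\nu_\varphi$. By (A2), $F(X_{n+1})=X_n$ almost surely, so the chain is the natural extension of $(F,\nu_\varphi)$ with time reversed. Moreover,
$$
\int f\cdot g\circ F^{\circ n}\,d\nu_\varphi=\int Q^nf\cdot g\,d\nu_\varphi .
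$$
Exponential decay of correlations is thus a consequence of the spectral gap.

\subsection{The Bernoulli Property}

By Ornstein's theory \cite{ornstein}, a very weak Bernoulli process is isomorphic to a Bernoulli shift, and an increasing union of Bernoulli factors is Bernoulli, possibly of infinite entropy. It therefore suffices to show that the process $\xi(X_n)$ is very weak Bernoulli for every finite Borel partition $\xi$.

By the spectral gap, there is an $N$ with $[Q^Ng]_\beta\le\frac12[g]_\beta$ for all $g$. By Kantorovich duality for the metric $d^\beta$, the $N$-step transition probabilities from any two points can be coupled, measurably in the points, so that the expectation of $d^\beta$ is at least halved. Start two copies $X,X'$ of the chain from independent points with law $\nu_\varphi$, and use this coupling at the times $kN$. Then $d(X_{kN},X'_{kN})\to0$ in probability.

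The intermediate states are $X_{kN-j}=F^{\circ j}(X_{kN})$, $0\le j<N$. By Lusin's theorem, the finite-valued map $x\mapsto(\xi(F^{\circ j}(x)))_{j<N}$ is continuous on a compact set of almost full measure. Since $X_{kN}$ and $X'_{kN}$ both have law $\nu_\varphi$, the probability that $\xi(X_n)\ne\xi(X_n')$ tends to $0$.

It follows that the $\bar d$-distance between the law of $(\xi(X_1),\dots,\xi(X_n))$ given $X_0$ and its unconditional law tends to $0$ in mean. The past $(\xi(X_n))_{n\le0}$ is a function of $X_0$. By the convexity of $\bar d$, the process is very weak Bernoulli.

\subsection{Central and Local Limit Theorems}

Decreasing $\beta$ if necessary, we may assume that $g\in C^\beta$. The operators $Q_tf=Q(e^{itg}f)$ form an analytic family on $C^\beta$, and $Q_0$ has a spectral gap. In this situation, the Nagaev-Guivarc'h theorem \cite{GH,HH} gives the Central Limit Theorem with $\sigma^2=\lim\frac1n\int(S_ng)^2d\nu_\varphi$. It also gives the Local Limit Theorem in (ii), provided that $\sigma>0$ and that $Q_t$ has spectral radius less than $1$ for every real $t\ne0$.

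We check these two conditions when $F$ has infinite degree and $g\not\equiv0$. Fix a point $x_0\in\Sigma_1$. By (A4), it lies in $\supp\mu_\alpha$ for every $\alpha$.

\medskip

{\em Variance.} Let $w=\sum_{n\ge1}Q^ng\in C^\beta$ and $M=g+w-w\circ F$. Then $QM=0$, so the functions $M\circ F^{\circ k}$ are orthogonal and $\sigma^2=\int M^2d\nu_\varphi$. If $\sigma=0$, then for $\nu_\varphi$-a.e.\ $\alpha$, the continuous function $g+w$ equals $w(\alpha)$ on $\supp\mu_\alpha$. Evaluating at $x_0$ shows that $w$ is constant $\nu_\varphi$-a.e. Hence $g=0$ almost everywhere, and everywhere since $\nu_\varphi$ has full support. This is a contradiction.

\medskip

{\em Aperiodicity.} By Theorem \ref{essential} and Lemma \ref{drop}, $r_e(Q_t)<1$. As $Q_t$ does not increase the supremum norm, we only need to exclude an eigenfunction $f$ with a unimodular eigenvalue $\omega$. For such an $f$, (\ref{eq:rigid}) gives $e^{itg(x)}f(x)=\omega f(\alpha)$ for $x\in\supp\mu_\alpha$. Taking $x=x_0$ shows that $f$ is constant. Then $e^{itg}=\omega$ on $\bigcup_\alpha\supp\mu_\alpha$, which is dense since $\nu_\varphi$ has full support. As the circle is connected, $g$ is constant. Having mean zero, it vanishes, which is again a contradiction.

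\subsection{Large Deviations}

We use Kifer's theorem \cite[Theorem 2.1]{kifer}. Let $\zeta_n$ be random probability measures on a compact metric space, such that
$$
\Gamma(\psi)=\lim_{n\to\infty}\frac1n\log\mathbb E\exp\Bigl(n\int\psi\,d\zeta_n\Bigr)
$$
exists for every continuous $\psi$, and let $\Gamma^*$ be the Legendre transform of $\Gamma$. If $\int\psi\,d\nu-\Gamma^*(\nu)$ has a unique maximizer for every $\psi$ in a dense subspace, then $\zeta_n$ satisfies the large deviation principle with rate function $\Gamma^*$.

For the empirical measures, the expectation is
$$
\int e^{S_n\psi}\,d\nu_\varphi=e^{-nP(\varphi)}\int\LL_{\varphi+\psi}^n\rho_\varphi\,dm_\varphi .
$$
By Theorem \ref{rpf}, $\Gamma(\psi)=P(\varphi+\psi)-P(\varphi)$ for H\"older $\psi$, and by uniform approximation, for all continuous $\psi$. Lemma \ref{duality} gives $\Gamma^*(\nu)=I(\nu)-\int\varphi\,d\nu+P(\varphi)$. For H\"older $\psi$, the maximizer is unique by Theorem \ref{variational}(iii). This completes the proof of Theorem \ref{stochastic}.

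\begin{remark}
The proofs of exponential mixing, the Bernoulli property and the Central Limit Theorem only use the spectral gap. They apply without change in cases (i) and (ii) of Theorem \ref{dichotomy}.
\end{remark}

\end{document}
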